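\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{emp}[lemma]{}
\newtheorem{prob}[lemma]{Problem}
\theoremstyle{remark}
\newtheorem*{notn*}{Notation}

\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Oh}{\mathcal O}
\newcommand{\Cl}{\operatorname{Cl}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Vzero}{\operatorname{V_0}}
\newcommand{\bw}[1]{{\textstyle\bigwedge^{#1}}}
\newcommand{\tS}{\widetilde S}
\newcommand{\tC}{\widetilde C}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\proofname}{\textsc{Proof}}

\begin{document}

\title{A degree bound for birationally solid Fano 3-folds}
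\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A Fano 3-fold is solid if it is birational neither to a conic bundle nor to a del Pezzo fibration. We prove that a solid Fano 3-fold, with arbitrary $\QQ$-factorial terminal singularities and Picard number~1, has anticanonical degree at most $7/2$ unless it is a quartic, a double quadric or the intersection of a quadric and a cubic. In particular, every Fano 3-fold of degree greater than~6 is birational to a conic bundle or a del Pezzo fibration, and this bound is optimal. We deduce a sharp bound for the dimension of a linear system of K3 surfaces on a solid 3-fold.
\end{abstract}

\section{Introduction}

This paper is about the following question. A \emph{Fano 3-fold} has $\QQ$-factorial terminal singularities and Picard number~1.

\begin{prob}\label{prob}
Call a Fano 3-fold \emph{solid} if it is not birational to a Mori fibre space over a base of positive dimension. Which Fano 3-folds are solid?
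\end{prob}

The notion is due to Shokurov and the name to Abban and Okada~\cite{AO}. Birationally rigid 3-folds are solid, so the main source of examples is this.

\begin{thm}[\cite{CPR}, \cite{CP17}]\label{thm:95}
Every quasismooth member of the 95 families of Fano 3-fold weighted hypersurfaces of index~1 is birationally rigid.
\end{thm}

On a solid 3-fold the simplest fibrations are those with fibres of Kodaira dimension~0. Ryder~\cite{Ry} studies the elliptic and K3 fibrations birational to general members of the 95 families, and they were classified in \cite{Ch07} and~\cite{CP09}. That classification starts from Theorem~\ref{thm:95}. Problem~\ref{prob} asks how far its setting extends among all Fano 3-folds.

Most answers so far concern families given by equations. Solid quasismooth hypersurfaces of higher index are classified in \cite{ACP} and~\cite{Ok}. Corti and Mella~\cite{CM} showed that a general $X_{3,4}\subset\PP(1,1,1,1,2,2)$ is solid but not rigid, and the survey~\cite{DO} describes much further work in low codimension. For Fano index at least~2 there are criteria for nonsolidity due to Campo and Duarte Guerreiro~\cite{CD} and to Prokhorov~\cite{Pr}. One expects all sufficiently large Fano 3-folds to be nonsolid; compare \cite[\S9]{DO}. However, singular Fano 3-folds have not been classified, so this cannot be checked family by family. We prove it, with size measured by the degree, for all singularities and all indices.

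\begin{notn*}
For a Fano 3-fold $X$ we write $A=-K_X$ and $P_m=h^0(X,mA)$. If the pair $(X,|A|)$ is canonical then, as in~\cite{Ry}, $\Vzero(X,|A|)$ is the set of exceptional divisorial valuations of discrepancy~0 for this pair.
\end{notn*}

\begin{thm}\label{thm:main}
Let $X$ be a solid Fano 3-fold. Then one of the following holds.
\begin{itemize}
\item[(a)] $A^3=6$, $P_1=6$ and $X$ is a complete intersection $X_{2,3}\subset\PP^5$.
\item[(b)] $A^3=4$, $P_1=5$ and $X$ is a quartic in $\PP^4$ or a double cover of a quadric in~$\PP^4$.
\item[(c)] $A^3\le 7/2$ and $P_1\le4$.
\end{itemize}
Moreover, if $P_1=4$ then $P_2\le13$, and if $P_1=3$ then $P_2\le8$ and $A^3<3$.
\end{thm}

Cases (a) and~(b) occur, by \cite{IPu} and Theorem~\ref{thm:95}. Family~4 of the~95, $X_6\subset\PP(1,1,1,2,2)$, has $P_1=3$ and $P_2=8$. The example of Corti and Mella has degree~3; we do not know whether the value $7/2$ in~(c) is attained.

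\begin{cor}\label{cor:can}
Let $W$ be a rationally connected projective 3-fold with canonical singularities. If $-K_W$ has volume greater than~6, or if $h^0(-K_W)\ge7$, then $W$ is birational to a conic bundle or a del Pezzo fibration.
\end{cor}

\begin{cor}\label{cor:K3}
On a solid Fano 3-fold, a linear system whose general member is birational to a K3 surface has dimension at most~5.
\end{cor}

A general $X_{2,3}$ shows that both corollaries are sharp.

\begin{emp}
Here is an outline of the proof. If $P_1\le1$ the bound is numerical. If $P_1\ge2$, solidity forces a general elephant $S\in|A|$ to be a Du Val K3 surface. Solidity also passes to very general deformations, so we can arrange that $X$ has only quotient singularities and that every curve on $S$ is cut out by a divisor of~$X$. The main step, Theorem~\ref{thm:min}, says roughly that $|A|$ is then the smallest mobile system on~$X$, even after base conditions along $\Vzero(X,|A|)$ are imposed. When the degree is too large, we contradict this by imposing seven conditions on $|2A|$ at one singular point. That settles $P_1=2$ and~3. For $P_1\ge5$ the deformed 3-fold is smooth, and for $P_1=4$ a large degree produces another model with $P_1\ge7$.

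Several tools are borrowed. The Gorenstein model of $(X,|A|)$ is due to Alexeev~\cite{Al}, and Lemma~\ref{lem:adj} is close to arguments of \cite{Al} and~\cite{CD}. Sano~\cite{Sa} used $\QQ$-smoothing, together with work of Takagi~\cite{Ta}, to get $P_1\le10$ for non-Gorenstein Fano 3-folds of index~1 with a Du Val elephant. Our Noether--Lefschetz argument is an orbifold version of Beauville's~\cite{Be}. The subsystem of $|2A|$ is modelled on the pencil of del Pezzo surfaces on $X_{4,4}\subset\PP(1,1,1,2,2,2)$; see~\cite{AZ}.
\end{emp}

\subsection*{Contents of this paper}

The proof of Theorem~\ref{thm:main} is divided by method. Section~\ref{sec:coarse} collects elementary properties of solid 3-folds and treats $P_1\le1$. Section~\ref{sec:def} puts $X$ in general position. Section~\ref{sec:min} proves Theorem~\ref{thm:min} and treats $P_1=2$ and~3. Section~\ref{sec:rest} treats $P_1\ge4$ and deduces the corollaries.

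\subsection*{Conventions and assumptions}

\begin{emp}
We work over $\CC$ with the terminology of~\cite{KM}. A 3-fold is normal and projective, and the word solid is applied to any rationally connected 3-fold with the property in Problem~\ref{prob}. Divisors are integral Weil divisors unless fractional coefficients are shown. A divisor is \emph{$\QQ$-effective} if some positive multiple has a nonzero section.
\end{emp}

\begin{emp}
We use the minimal model program (MMP) and the abundance theorem~\cite{KMM} for klt 3-fold pairs. A rationally connected klt 3-fold has $H^i(\Oh)=0$ for $i>0$, and its torsion line bundles are trivial. Facts about linear systems on K3 surfaces are from~\cite{SD}.
\end{emp}

\section{Uniruled pencils and coarse numerics}\label{sec:coarse}

\begin{lemma}\label{lem:pencil}
A solid 3-fold has no dominant rational map to a curve whose general fibre has uniruled components.
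\end{lemma}

\begin{proof}
Resolve such a map and run the MMP over the curve. The result is a Mori fibre space whose base dominates the curve.
\end{proof}

\begin{lemma}\label{lem:adj}
Let $Y$ be a solid 3-fold and $T$ a divisor with $h^0(T)\ge2$. Then $K_Y+T$ is $\QQ$-effective. In particular, no pencil contained in $|{-K_Y}|$ has a fixed component.
\end{lemma}

\begin{proof}
Take a resolution $W\to Y$ on which the mobile part of a pencil in $|T|$ is free, and let $M,M_1,M_2$ be general members of this mobile part. Run the MMP for $K_W+\frac12(M_1+M_2)$. If it ends with a minimal model then $K_W+M$ is $\QQ$-effective by abundance, and we push forward to~$Y$.

Otherwise it ends with a contraction $W'\to B$ of fibre type, with $-(K_{W'}+M')$ relatively ample. If $\dim B>0$, the composite with any nonconstant rational function on $B$ contradicts Lemma~\ref{lem:pencil}. If $B$ is a point then $\rho(W')=1$, so $-(K_{W'}+M_0)$ is ample for each component $M_0$ of~$M'$. By adjunction $M_0$ is uniruled, which again contradicts Lemma~\ref{lem:pencil}.
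\end{proof}

\begin{lemma}\label{lem:gen}
Let $\mathcal X\to T$ be a flat projective family of rationally connected 3-folds over an irreducible variety. If one fibre $X_0$ is solid then so is a very general fibre.
\end{lemma}

\begin{proof}
Suppose not. Very general fibres are isomorphic, as schemes, to the geometric generic fibre. After base change we may therefore assume that $T$ is a smooth curve and that $\mathcal X$ has a rational function $\phi$ such that $\mathcal X\dashrightarrow T\times\PP^1$ is dominant, with general fibres covered by rational curves. The valuation of $X_0$ restricts to a nontrivial, hence divisorial, valuation of $\CC(T)(\phi)$. So there are smooth models $\mathcal X'$ of $\mathcal X$ and $B$ of $T\times\PP^1$, and a projective morphism $\mathcal X'\to B$ which maps the transform $X_0'$ of $X_0$ onto a curve~$B_0$. It is flat over a general point of~$B_0$. By specialisation the fibre over such a point is covered by rational curves. Thus $X_0'\to B_0$ contradicts Lemma~\ref{lem:pencil}.
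\end{proof}

\begin{lemma}\label{lem:model}
Let $W$ be a solid 3-fold.
\begin{itemize}
\item[(a)] If $W$ has canonical singularities, it is birational to a Fano 3-fold with $P_m\ge h^0(-mK_W)$ for all $m\ge1$.
\item[(b)] Suppose that $W$ is smooth, $|M|$ is free, $R$ is effective of Iitaka dimension~0, and $K_W+M$ is linearly equivalent to $0$ or to~$R$. Then $W$ is birational to a Fano 3-fold with $P_1\ge h^0(R-K_W)$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Run the MMP on a crepant $\QQ$-factorial terminal model. No step decreases $h^0(-mK)$, and the final base is a point.

(b) For general $M_1,M_2\in|M|$ and small $\epsilon>0$, the klt divisor $K_W+\frac12(M_1+M_2)+\epsilon R$ is $\QQ$-linearly equivalent to a positive multiple of~$R$. By abundance its MMP $W\dashrightarrow W'$ contracts~$R$, so $h^0(-K_{W'})\ge h^0(R-K_W)$. Each step is nonpositive for $K_W+M$, so the pair $(W,|M|)$ stays canonical. Hence (a) applies to~$W'$.
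\end{proof}

\begin{emp}
Let $X$ be a Fano 3-fold. Its basket consists of points $\frac1r(1,-1,b)$ with $b$ prime to $r$ and $0<b\le r/2$. Summing over the basket, put
\[ \sigma=\sum\frac{b(r-b)}r,\qquad N=\sum b,\qquad \tau=\sum\Bigl(r-\frac1r\Bigr). \]
Thus $X$ is Gorenstein if and only if $\sigma=0$. Reid's Riemann--Roch formula \cite[\S10]{Re} gives
\begin{equation}\label{RR}
A^3=2P_1-6+\sigma,\qquad P_2=5P_1-10+N
\end{equation}
and $\tau=24-Ac_2(X)$. Liu and Liu~\cite{LL} prove that every Fano 3-fold satisfies $A^3\le4Ac_2(X)$. Therefore
\begin{equation}\label{Miy}
\tau\le24-\tfrac14A^3 .
\end{equation}
\end{emp}

\begin{emp}\textbf{Proof of Theorem~\ref{thm:main} assuming $P_1\le1$.}
Suppose $A^3>7/2$. Then $\sigma>15/2$ and $\tau<23+\frac18$. Let $n$ be the number of points of the basket with $r=2$. Since $4b(r-b)\le r^2-1$ for $r\ge3$, we have $30<4\sigma\le\tau+n/2$, so $n\ge14$. Each point with $r=2$ contributes $3/2$ to $\tau$ and any other point at least $8/3$. So there are no other points, $n\le15$ and $\sigma\le15/2$, a contradiction. \qed
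\end{emp}

\section{Deforming the elephant}\label{sec:def}

From now on $X$ is a solid Fano 3-fold with $P_1\ge2$.

\begin{lemma}\label{lem:Y}
The pair $(X,|A|)$ is canonical. There is a birational morphism $\pi\colon Y\to X$, extracting exactly the valuations of $\Vzero(X,|A|)$, such that $Y$ is terminal and factorial. For $H=-K_Y$, the system $|H|$ is free and is the transform of~$|A|$. Its general member is a smooth K3 surface, and a general member of $|A|$ has Du Val singularities.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:adj}, $|A|$ is mobile. On a resolution $W$ where its transform $|M|$ is free, $K_W+M\sim\sum a_iE_i$, where the $E_i$ are exceptional and the $a_i$ are the discrepancies of the pair. This divisor is $\QQ$-effective by Lemma~\ref{lem:adj}. An effective divisor equivalent to a multiple of it is exceptional, hence equal to that multiple. So all $a_i\ge0$.

Let $Y$ be a $\QQ$-factorial terminal modification of the pair~\cite[\S1]{Al}. The transform of $|A|$ is $|H|$, and $(Y,|H|)$ is terminal. By \cite[1.22]{Al}, $|H|$ has at worst isolated base points, at which $Y$ is smooth and $|H|$ has multiplicity~1. So $Y$ is Gorenstein, hence factorial~\cite{Cu}, and a general $S_Y\in|H|$ is smooth. It is a K3 surface because $H^1(K_Y)=H^2(K_Y)=0$. The restriction of $|H|$ to $S_Y$ is complete and has no fixed curve, so it is free. Finally $(X,\pi(S_Y))$ is crepant to the plt pair $(Y,S_Y)$, so $\pi(S_Y)$ is normal and $S_Y$ is a crepant resolution of it.
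\end{proof}

\begin{prop}\label{prop:gen}
$X$ deforms to a solid Fano 3-fold with the same $A^3$ and $P_m$, which we again call~$X$, on which a very general $S\in|A|$ has the following properties.
\begin{itemize}
\item[(a)] $X$ and $S$ are smooth outside finitely many points, near each of which $X$ is analytically $\CC^3_{s,t,z}/\frac1r(1,-1,b)$ and $S=\{z=0\}$.
\item[(b)] $\rho(S)=1$ and the restriction $\Cl X\to\Cl S$ is surjective.
\item[(c)] $H^0(X,M)\to H^0(S,M|_S)$ is surjective for every divisor $M$ on~$X$.
\end{itemize}
\end{prop}

\begin{proof}
Deformations of $X$ are unobstructed \cite[Theorem~1.7]{Sa}. Take a projective family over a smooth irreducible base which contains $X$ and is versal at each point. After shrinking the base, its fibres are Fano 3-folds in our sense with the same $A^3$ and~$P_m$; see \cite[\S12.1]{KM92} and~\cite{dFH}. The pairs consisting of a fibre and one of its elephants form a projective bundle over the base. Sano \cite[Theorem~1.9]{Sa} proves that a Fano 3-fold together with a Du Val elephant deforms to a pair satisfying~(a). So by Lemmas~\ref{lem:Y} and~\ref{lem:gen}, a very general pair $(X,S)$ satisfies~(a) and has $X$ solid.

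For (b) we regard $X$ and $S$ as orbifolds, to which Hodge theory applies. Since $T_X(-S)=\Omega^2_X$, there is an exact sequence
\[ H^1(T_X(-\log S))\to H^1(T_S)\to H^2(\Omega^2_X), \]
and the last space has dimension $b_4(X)=b_2(X)=1$. Our family of pairs is versal and $(X,S)$ is very general in it. Hence each divisor class on $S$ stays of type $(1,1)$ in every direction coming from the first space. The pairing $H^1(T_S)\times H^{1,1}(S)\to H^{0,2}(S)$ is perfect, so these classes lie on a line. Thus $\rho(S)=1$.

In integral orbifold cohomology we have $\Cl X=H^2(X,\ZZ)$ and $\Cl S\subset H^2(S,\ZZ)$. The complement $U=X\smallsetminus S$ is a smooth affine 3-fold. The cokernel of $H^2(X,\ZZ)\to H^2(S,\ZZ)$ embeds in $H^3_c(U,\ZZ)=H_3(U,\ZZ)$, which is torsion free by the Andreotti--Frankel theorem. Every element of $\Cl S$ is torsion in this cokernel, so it comes from~$X$.

For (c) it is enough that $H^1(X,M)=0$ for every divisor~$M$. Either $M-K_X$ or $-M$ is ample, so this follows from Kawamata--Viehweg vanishing and duality.
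\end{proof}

The numerical assertions of Theorem~\ref{thm:main} are unaffected by this deformation. We therefore take $(X,S)$ as in Proposition~\ref{prop:gen}, except at the end of~\ref{pf5}, where we return to the original 3-fold.

\section{The minimal system method}\label{sec:min}

\begin{thm}\label{thm:min}
Let $M$ be a divisor on $X$, and let $V\subset H^0(X,M)$ be a subspace defined by conditions $v(u)\ge m_v$ with $v\in\Vzero(X,|A|)$. If $\dim V\ge2$ then either
\begin{itemize}
\item[(a)] $V\supset w\cdot H^0(A)$ for some nonzero $w\in H^0(M-A)$, or
\item[(b)] $P_1=2$ and some nonzero element of $V$ is divisible by a section of~$A$.
\end{itemize}
\end{thm}

\begin{proof}
Take $Y$ and $H$ as in Lemma~\ref{lem:Y} and write $V=H^0(Y,T_0)$. If $h^0(T_0-H)>0$ then (a) holds, so assume $h^0(T_0-H)=0$. Among the divisors $T\le T_0$ with $h^0(T)\ge2$, choose one for which $h^0(T)$ is least and $|T|$ is mobile. Put $D=K_Y+T$. Then
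\begin{equation}\label{D}
h^0(D)=0,\quad\text{but $D$ is $\QQ$-effective by Lemma~\ref{lem:adj}.}
\end{equation}

\textsc{Step 1: we may assume that $T$ is nef.}
Let $\Delta$ be half the sum of two general members of~$|H|$. Then $(Y,\Delta)$ is klt and $K_Y+\Delta\sim_\QQ0$. So we can run the $T$-MMP, and nef $\QQ$-effective divisors are semiample. Each step is small, since $|T|$ is mobile. A Gorenstein terminal 3-fold has no $K$-negative small contraction~\cite{Cu}, and $H$ is nef, so each step is a flop. After a flop $Y$ is still terminal and factorial and $|H|$ is still free. We replace $Y$ by the end product and let $S_Y\in|H|$ be general.

\begin{claim*}
If $L$ is a nef $\QQ$-effective divisor on $Y$, then $H^0(Y,L)\to H^0(S_Y,L)$ is surjective. In particular $h^0(L)>0$.
\end{claim*}

Indeed, $L$ is semiample. If it is torsion then it is trivial. Otherwise Lemma~\ref{lem:adj}, applied to a multiple of~$L$, shows that $h^0(mL-S_Y)>0$ for some~$m$. Under these hypotheses Koll\'ar's injectivity theorem \cite[2.2]{Ko}, applied on a resolution, says that $H^1(K_Y+L)\to H^1(K_Y+L+S_Y)$ is injective. This is the required surjectivity. The last assertion holds because a nef divisor on a K3 surface has a section.

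\textsc{Step 2: $h^0(T)=2$.}
Suppose $h^0(T)\ge3$ and run the $D$-MMP. We check that at each stage the 3-fold is terminal and factorial and the transform of $T$ is nef. Given this at one stage, the next ray is $K$-negative, and it is not of fibre type by~(\ref{D}). By Cutkosky's classification~\cite{Cu} it contracts a divisor $E$ in one of three ways.
\begin{itemize}
\item[(i)] $E$ goes to a curve in the smooth locus of the target, and the fibres $\ell$ have $K\ell=-1$. Then $T\ell=0$ and $T$ descends.
\item[(ii)] $E$ goes to a smooth point. Then the image of $T$ is nef.
\item[(iii)] $E$ is a plane or an irreducible quadric, it goes to a point, and its lines have $K\ell=-1$.
\end{itemize}
In case (iii) $\Oh_E(T)$ is trivial, so containing $E$ is one condition on the members of~$|T|$. Back on $Y$ this gives $h^0(T-E)=h^0(T)-1\ge2$, contrary to the choice of~$T$. So only (i) and~(ii) occur, and they preserve our hypotheses.

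We end with a morphism $\mu\colon Y\to Y'$ such that $D'=\mu_*D$ is nef and Cartier and $D-\mu^*D'$ is effective. The claim, applied to $\mu^*D'$, contradicts~(\ref{D}).

\textsc{Step 3: $P_1=2$.}
By the claim and~(\ref{D}), $H^0(Y,T)\to H^0(S_Y,T)$ is an isomorphism. So $|T|$ restricts to an elliptic pencil $|\Phi|$ on~$S_Y$. Choose an effective divisor $R\sim mD$ with $m>0$; we may assume it does not contain~$S_Y$. Then $0\le R\Phi=-mH\Phi$, so $H|_{S_Y}\sim k\Phi$ with $k\ge1$. Now $R|_{S_Y}\sim m(1-k)\Phi$, so $R$ is disjoint from~$S_Y$, and $|H|$ contracts each component of $R$ to a point. If $P_1\ge3$, such a component would be fixed in a pencil of~$|H|$, which Lemma~\ref{lem:adj} forbids. In that case $R=0$, so $D$ is torsion and therefore trivial, contrary to~(\ref{D}).

\textsc{Step 4: conclusion.}
We first show that at most one member of the pencil $|A|$ on $X$ fails to be integral. Its members other than $S$ all cut the same curve on~$S$. Fix a component $C_1$ of this curve and, using Proposition~\ref{prop:gen}, an effective divisor $G_1$ with $G_1|_S=C_1$. Write a nonintegral member as $G+G'$, with both terms effective and nonzero and $G|_S\ge C_1$. Then $h^0(G-G_1)>0$ by Proposition~\ref{prop:gen}(c), while $h^0(G)=1$ by Lemma~\ref{lem:adj}. So $G\ge G_1$. As $|A|$ is mobile, only one member can contain~$G_1$.

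Now suppose that (b) fails. The two pencils $|H|$ and $|T|$ define a map $\psi=(f,\phi)\colon Y\dashrightarrow\PP^1\times\PP^1$. Let $\Omega$ be the image of the open set on which $\psi$ is defined and smooth. An elliptic K3 surface has no multiple fibres, so $\Omega$ contains $\{t\}\times\PP^1$ for all but finitely many~$t$. Since (b) fails, $\phi$ is defined and nonconstant on each integral member of~$|A|$. So $\Omega$ meets $\{t\}\times\PP^1$ for all but at most one~$t$. Thus the complement of $\Omega$ lies in the union of one such line and a finite set.

It follows that a general $T\in|T|$ is birational to an elliptic surface $T'\to\PP^1$ with at most one multiple fibre. From (\ref{D}) and $H^1(K_Y)=0$ we get $p_g(T')=0$, so $\chi(\Oh_{T'})\le1$. The number
\[ \chi(\Oh_{T'})-2+\sum(1-1/m_i) \]
in Kodaira's canonical bundle formula is therefore negative. Hence $T$ is uniruled, contrary to Lemma~\ref{lem:pencil}.
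\end{proof}

Let $C$ be a general member of the system cut on $S$ by $|A|$, which is complete of dimension $P_1-2$. Let $\tS\to S$ be the minimal resolution.

\begin{lemma}\label{lem:C}
Either $C$ is integral, or $P_1=2$ and $A^3\le7/2$.
\end{lemma}

\begin{proof}
By Proposition~\ref{prop:gen} and Theorem~\ref{thm:min}, a divisor $\Gamma$ on $S$ with $h^0(\Gamma)\ge2$ has $h^0(\Gamma-C)>0$. In particular no proper subdivisor of $C$ moves. If $P_1\ge3$, this and Bertini's theorem show that $C$ is integral.

Let $P_1=2$, and suppose that $C$ has distinct components $C_1$ and~$C_2$. As $\rho(S)=1$, there is a least $k$ with $h^0(kC_1)\ge2$. Then $kC_1\sim C+R$ with $R\ge0$. So $(k-1)C_1$ is equivalent to an effective divisor containing~$C_2$, which contradicts the choice of~$k$.

There remains the case $C=qC_1$ with $q\ge2$, in which $h^0(2C_1)=1$. Every singular point of $S$ lies on~$C_1$, because $A|_S$ is not Cartier there. If there were four such points, the transform $\tC_1$ would meet four disjoint exceptional curves $\alpha_i\subset\tS$. Then $(2\tC_1+\sum\alpha_i)^2\ge0$, so $2C_1$ would move. Hence there are at most three singular points. Also $\sum(r-1)<\rho(\tS)\le20$. So $\sigma\le\frac14\sum r\le\frac{22}4$, and $A^3\le7/2$ by~(\ref{RR}).
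\end{proof}

\begin{emp}\label{local}
Consider a singular point of $X$, in the coordinates of Proposition~\ref{prop:gen}(a) with $b\le r/2$. There $\Oh_X(A)$ is generated by $x=s^b$, $y=t^{r-b}$ and~$z$. For $0<j<r$ let $v_j$ be the monomial valuation with
\[ v_j(s)=\frac{r-j}r,\quad v_j(t)=\frac jr,\quad v_j(z)=c_j:=\frac1r\min\{b(r-j),\,j(r-b)\}. \]
These weights form a primitive vector of the toric lattice, and $v_j$ has discrepancy $c_j$ over~$X$. Moreover
\begin{equation}\label{vxy}
v_j(x)=c_j+\max\{b-j,0\},\qquad v_j(y)=c_j+\max\{j-b,0\}.
\end{equation}
So $v_j\in\Vzero(X,|A|)$. The first two weights of $v_j$ define the $j$th curve $\alpha_j$ of the exceptional chain in~$\tS$.
\end{emp}

\begin{lemma}\label{lem:mult}
Suppose $C$ is integral. Then its transform $\tC$ is the pullback of $C$ minus $\sum c_j\alpha_j$, summed over all singular points. At each singular point, every nonzero $w\in H^0(A)$ satisfies $v_b(w)=c_b$ if $P_1=3$, and $v_j(w)=c_j$ for all $j$ if $P_1=2$.
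\end{lemma}

\begin{proof}
Let $C'$ be the pullback of $C$ minus $\sum c_j\alpha_j$. By~(\ref{vxy}), $C'=\tC+Z$ with $Z$ effective and exceptional. We have $C'\alpha_b=1$ and $C'\alpha_j=0$ for $j\ne b$, so $C'^2=A^3-\sigma=2P_1-6$. On the other hand $\tC$ is an integral curve with $h^0(\tC)=P_1-1$, so $\tC^2=2P_1-6$ too. Thus $ZC'+Z\tC=0$. Both terms are nonnegative, so both vanish. Hence $Z^2=0$ and $Z=0$.

If $w|_S=0$ then $w$ is locally a unit times~$z$, and $v_j(w)=c_j$. Otherwise the divisor of $w$ on $\tS$ is $\sum c_j\alpha_j$ plus a member of~$|\tC|$, and if $v_j(w)>c_j$ then this member contains~$\alpha_j$. For $P_1=2$ the only member is~$\tC$. For $P_1=3$ the system $|\tC|$ is an elliptic pencil with $\alpha_b$ as a section, so no member contains~$\alpha_b$.
\end{proof}

\begin{emp}\textbf{Proof of Theorem~\ref{thm:main} assuming $P_1=2$ or $3$.}
By Lemma~\ref{lem:C} we may assume that $C$ is integral. By~(\ref{RR}) there is a singular point. Fix one, and set
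\[ V=\{u\in H^0(2A)\mid v_1(u)>2c_1\ \text{ and }\ v_{2b-1}(u)>2c_{2b-1}\}. \]
We claim that $V$ has codimension at most~7. A local monomial section of $2A$ can be written uniquely as $(st)^mx^iy^kz^l$, with integers satisfying
\[ i+k+l=2,\qquad l\ge0,\qquad m+bi\ge0,\qquad m+(r-b)k\ge0. \]
Put $n=\min\{i,k\}$, so that $n\le1$. By~(\ref{vxy}), the monomial violates one of the two conditions exactly when $m+(b-1)n\le0$. If $n<0$ then $m\ge-bn$, so this cannot happen. If $n=0$ it forces $m=0$, which gives $x^2$, $xz$, $z^2$, $yz$ and~$y^2$. If $n=1$ it gives $xy(st)^{-b}$ and $xy(st)^{1-b}$. This proves the claim.

Suppose $P_2\ge9$, so that Theorem~\ref{thm:min} applies to~$V$. If $P_1=2$, then $V$ contains a product of two nonzero sections of~$A$, contrary to Lemma~\ref{lem:mult}. If $P_1=3$, then $V$ contains the product of some nonzero $w\in H^0(A)$ with the equation of~$S$. Hence $v_1(w)>c_1$ and $v_{2b-1}(w)>c_{2b-1}$. By~(\ref{vxy}) none of the monomials $x,y,z$ occurs in~$w$, so $v_b(w)>c_b$. This also contradicts Lemma~\ref{lem:mult}. Therefore $P_2\le8$.

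If $P_1=3$, then (\ref{RR}) gives $A^3=\sigma<N\le3$. If $P_1=2$, it gives $N\le8$. The integral form $r^2-7br+13b^2$ is positive definite, so its value is at least~1. Equivalently,
\[ 13\,\frac{b(r-b)}r\le6b+r-\frac1r . \]
Summing and using~(\ref{Miy}), we get $13(A^3+2)=13\sigma\le48+24-\frac14A^3$. So $A^3\le184/53<7/2$. \qed
\end{emp}

\section{Tangent sections for the remaining 3-folds}\label{sec:rest}

We shall need to know that smooth Fano 3-folds of index~1 and genus~6, that is, of degree~10, are not solid. The classical constructions do not cover this family, so we include a proof.

\begin{emp}\label{GM}
Let $V_6$ be a vector space of dimension~6, and let $L\subset\bw3V_6$ be Lagrangian for the wedge product and without nonzero decomposable vectors. For a hyperplane $V_5\subset V_6$, the space $L\cap\bw3V_5$ has dimension $d\le3$, because $\Gr(3,V_5)$ has codimension~3. Choose $e_6\notin V_5$ and write the elements of $L$ as $\eta\wedge e_6+\theta$, with $\eta\in\bw2V_5$ and $\theta\in\bw3V_5$. The $\eta$ which occur form the annihilator $W$ of $L\cap\bw3V_5$, and $Q(\eta,\eta')=\theta\wedge\eta'$ is a symmetric form on~$W$. For $d=2$ let $X(L,V_5)$ be the divisor $Q=0$ in $\Gr(2,V_5)\cap\PP(W)$. For $d=3$ let it be the double cover $\zeta^2=Q$ of this intersection.

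Debarre and Kuznetsov \cite[\S3, Theorem~3.16 and Corollary~4.16]{DK} prove the following. Each $X(L,V_5)$ is a smooth Fano 3-fold of index~1 and genus~6, with $W^*\subset H^0(-K)$. Every such 3-fold arises in this way. The birational type of $X(L,V_5)$ depends only on~$L$.
\end{emp}

For a flag $V_2\subset V_4\subset V_6$, let $I=\bw2V_2\wedge V_6+\bw3V_4$. This is an isotropic subspace of dimension~6. We write $e_{ijk}$ for $e_i\wedge e_j\wedge e_k$.

\begin{lemma}\label{lem:flag}
For every Lagrangian $L\subset\bw3V_6$ there is a flag with $\dim(L\cap I)\ge2$.
\end{lemma}

\begin{proof}
The triples consisting of a flag, a 2-dimensional subspace $K\subset I$ and a Lagrangian $L\supset K$ form an irreducible projective variety of dimension $12+8+36=56$. The Lagrangian Grassmannian has dimension~55. So it suffices to find one triple at which the fibre of the projection to $L$ has tangent space of dimension at most~1.

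Give $e_1,\dots,e_6$ the weights $1,1,0,0,-1,-1$, and let $G_i\subset\bw3V_6$ be the part of weight~$i$. For the standard flag, $I=G_2\oplus G_1$. Let $K\subset G_1$ be spanned by
\begin{equation}\label{K}
k_1=e_{134}+e_{125},\qquad k_2=e_{234}+e_{126}.
\end{equation}
For $p_1,\dots,p_4\in B=\langle e_3,e_4\rangle$ put
\[ [p_1,p_2,p_3,p_4]=e_1\wedge(p_1\wedge e_5+p_2\wedge e_6)+e_2\wedge(p_3\wedge e_5+p_4\wedge e_6). \]
Let $\iota$ be a linear involution of $B$ with determinant~$-1$. Then $L_0=\{[p,\iota p,-\iota q,q]\mid p,q\in B\}$ is Lagrangian in~$G_0$, because $p\wedge q+\iota p\wedge\iota q=0$. We take
\[ L=K\oplus L_0\oplus(K^\perp\cap G_{-1})\oplus G_{-2}. \]

A tangent vector to the flag variety is an endomorphism $\xi_1+\xi_2$ of $V_6$, where $\xi_i$ lowers weights by~$i$. Since $L\cap I=K$, the tangent space of the fibre consists of those which, acting as derivations, map $K$ into $L+I$. That is, $\xi_1K\subset L_0$ and $\xi_2K\subset K^\perp$.

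Write $\xi_1(e_1\wedge e_2)=e_1\wedge\alpha+e_2\wedge\beta$ and $\xi_1(e_3\wedge e_4)=\gamma\wedge e_5+\delta\wedge e_6$. The vectors $\alpha,\beta,\gamma,\delta\in B$ determine~$\xi_1$, and
\[ \xi_1k_1=[\alpha+\gamma,\delta,\beta,0],\qquad \xi_1k_2=[0,\alpha,\gamma,\beta+\delta]. \]
If both lie in $L_0$ then $\alpha=\beta=0$, $\delta=\iota\gamma$ and $\gamma=-\iota\delta$, so $\xi_1=0$. Next write $\xi_2e_1=ae_5+be_6$ and $\xi_2e_2=ce_5+de_6$. The products $k_1\wedge\xi_2k_1$, $k_2\wedge\xi_2k_2$ and $k_2\wedge\xi_2k_1$ are $2b$, $-2c$ and $d-a$ times $e_1\wedge\dots\wedge e_6$. So only one parameter is left.
\end{proof}

\begin{prop}\label{prop:GM}
A smooth Fano 3-fold of index~1 and genus~6 is not solid.
\end{prop}

\begin{proof}
Let $L$ be its Lagrangian. By~\ref{GM} we are free to choose~$V_5$. Take a flag as in Lemma~\ref{lem:flag} and a basis adapted to it. An element of $K=L\cap I$ has the form $v\wedge e_3\wedge e_4+e_1\wedge e_2\wedge w$ with $v\in V_2$, and it is decomposable if $v=0$ or $w\in V_4$. So $v$ and $w$ define isomorphisms $K\to V_2$ and $K\to V_6/V_4$. In particular $I=K\oplus\bw3V_4$. Also, for any hyperplane $V_5\supset V_4$, we can choose the basis so that $V_5=\langle e_1,\dots,e_5\rangle$ and $K$ is given by~(\ref{K}).

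The image of $L\cap I^\perp$ in $I^\perp/I=V_2\otimes(V_4/V_2)\otimes(V_6/V_4)$ has dimension~4. A linear form $\lambda$ on $V_6/V_4$ maps this image to the 4-dimensional space $V_2\otimes(V_4/V_2)$. The determinant is a binary quartic in~$\lambda$; choose a nontrivial zero and let $V_5\subset V_6$ be its kernel. Then some element of $L\smallsetminus I$ lies in $\bw3V_5+I=\bw3V_5+K$. After subtracting an element of $K$ it lies in $\bw3V_5$, and it is independent of~$k_1$. So $\dim(L\cap\bw3V_5)\ge2$, and $X'=X(L,V_5)$ is defined.

Let $p_{ij}$ be the Pl\"ucker coordinates. The element $k_1$ gives the equation $p_{25}+p_{34}=0$ on~$W$. The element $k_2$ shows that $e_1\wedge e_2\in W$ and that $Q(e_1\wedge e_2,\,\cdot\,)=-p_{15}$. So $e_1\wedge e_2$ defines a point $P\in X'$, and $Q$ is $-2p_{12}p_{15}$ plus a form in the coordinates other than~$p_{12}$. Hence $p_{15}$ vanishes to order at least~2 at~$P$. The Pl\"ucker relations
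\[ p_{12}p_{34}=p_{13}p_{24}-p_{14}p_{23},\qquad p_{12}p_{j5}=p_{1j}p_{25}-p_{2j}p_{15}\quad(j=3,4) \]
now show that $p_{25}$ vanishes to order at least~2, and then that $p_{35}$ and $p_{45}$ vanish to order at least~3. These two forms are independent on~$W$, since a relation would give a decomposable vector $e_1\wedge e_2\wedge v$ in~$L$. On the blowup of $P$ they span an anticanonical pencil with the exceptional divisor as a fixed component. By Lemma~\ref{lem:adj}, $X'$ is not solid.
\end{proof}

We return to the pair $(X,S)$ of Proposition~\ref{prop:gen}.

\begin{lemma}\label{lem:sing}
If $P_1\ge5$ then $X$ is smooth. If $P_1=4$ then every singular point of $X$ is of type $\frac12(1,1,1)$.
\end{lemma}

\begin{proof}
Write a singular point as $\frac1r(1,a,r-a)$, and let $E\subset Y$ be the exceptional divisor of the blowup with these weights. Its discrepancy is $1/r$, and local sections of $A$ have order in $\frac1r+\ZZ_{\ge0}$ along~$E$. There are three monomials of order $1/r$ if $r=2$, and at most two otherwise. So $h^0(-K_Y-E)\ge P_1-3$, and $h^0(-K_Y-E)\ge P_1-2$ if $r\ge3$. But $h^0(-K_Y-E)\le1$ by Lemma~\ref{lem:adj}.
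\end{proof}

\begin{emp}\label{pf5}\textbf{Proof of Theorem~\ref{thm:main} assuming $P_1\ge5$.}
Now $X$ is smooth, so we can use the classification and the classical constructions in~\cite{IPr}. If the index is at least~2 then the ample generator of $\Cl X$ moves, contrary to Lemma~\ref{lem:adj}. So the index is~1, and the genus $g=P_1-2$ is at most~10 or equal to~12. For $g=7,9,10,12$ the 3-fold is rational. For $g=8$ it is birational to a cubic 3-fold, and for $g=5$ to a conic bundle. None of these is solid, and Proposition~\ref{prop:GM} excludes $g=6$. Hence $(A^3,P_1)=(4,5)$ or $(6,6)$.

The original 3-fold has the same invariants, so it is Gorenstein by~(\ref{RR}). By Lemma~\ref{lem:Y} its anticanonical system restricts to a complete ample system on a Du Val K3 surface. By~\cite{SD}, either $|A|$ embeds it as a quartic or an $X_{2,3}$, or the image is a surface or 3-fold of minimal degree. Any such image other than a smooth quadric 3-fold is covered by divisors, each contained in a pencil of hyperplanes. Lemma~\ref{lem:adj} excludes these, and a smooth quadric is covered twice. This gives (a) and~(b). \qed
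\end{emp}

In particular we now know that every solid Fano 3-fold has $P_1\le6$.

\begin{emp}\textbf{Proof of Theorem~\ref{thm:main} assuming $P_1=4$.}
By Lemma~\ref{lem:sing} and~(\ref{RR}), $X$ has $N$ points $\frac12(1,1,1)$, with $A^3=2+N/2$ and $P_2=10+N$. We must show that $N\le3$. Suppose $N\ge4$.

Let $Y\to X$ be the blowup of the singular points, with exceptional planes $F_1,\dots,F_N$, and put $H=-K_Y$. The transform of $S$ is $\tS\in|H|$, and the $\beta_i=F_i\cap\tS$ are disjoint $(-2)$-curves with $H\beta_i=1$. By Lemmas~\ref{lem:C} and~\ref{lem:mult}, $H|_{\tS}\sim\tC$ is an integral curve of square~2. So $|H|$ is free and defines a morphism $f\colon Y\to\PP^3$ of degree~2.

We claim that $H|_{\tS}$ is ample. If not, $\tS$ contains a $(-2)$-curve $\gamma$ contracted by~$f$. Since $\tS$ is general, $\gamma$ is a component of a general fibre of a prime divisor $E$ which $f$ maps onto a curve. This curve is not a line, since $h^0(H-E)\le1$ by Lemma~\ref{lem:adj}. So $\tS$ contains a second general fibre of $E$, and hence a curve $\gamma'$ which is disjoint from $\gamma$ and numerically equivalent to it on~$Y$. By Proposition~\ref{prop:gen}(b), a multiple of the class of $\gamma$ on $\tS$ is restricted from~$Y$. This gives $-2=\gamma^2=\gamma\gamma'=0$, which proves the claim.

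As $h^0(F_1,H)=3$, there is a divisor $F'\in|H-F_1|$. The curve $\beta'=F'|_{\tS}$ has $H\beta'=1$, so it is integral. Also $\beta'^2=-2$ and $\beta'\beta_i=1$ for $i\ge2$. Thus
\[ R=F'+F_2+F_3+F_4 \]
cuts a $D_4$ configuration on $\tS$, which is negative definite. A ratio of two sections of $mR$ is therefore constant on very general members of $|H|$, and so is constant. Hence $R$ has Iitaka dimension~0.

The pullback of $2A$ is $2H+\sum F_i$, and it is trivial on each~$F_i$. So $h^0(2H+F_2+F_3+F_4)\ge(10+N)-(N-3)=13$. This divisor restricts to $\Oh(2)$ on~$F_1$, whence
\[ h^0(H+R)=h^0(2H+F_2+F_3+F_4-F_1)\ge7. \]
By Lemma~\ref{lem:model}(b) with $M=H$, $X$ is birational to a Fano 3-fold with $P_1\ge7$. This contradicts~\ref{pf5}, and the proof of Theorem~\ref{thm:main} is complete. \qed
\end{emp}

\begin{emp}\textbf{Proof of the corollaries.}
Corollary~\ref{cor:can} follows from Theorem~\ref{thm:main} and Lemma~\ref{lem:model}(a).

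For Corollary~\ref{cor:K3}, assume that the system has dimension at least~2. Pass to a resolution $W$ on which it is free, and let $M$ be a general member. Then $h^0(K_W+M)=p_g(M)=1$; take $R\in|K_W+M|$. All plurigenera of $M$ equal~1, so a ratio of two sections of $mR$ is constant on each general member. Two general points lie on such a member, so the ratio is constant and $R$ has Iitaka dimension~0. Lemma~\ref{lem:model}(b) and Theorem~\ref{thm:main} now give $h^0(M)\le6$. \qed
\end{emp}

\end{document}
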